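\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\br}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Isogenies of elliptic curves and half of the $K(2)$-local sphere}
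\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the group of quasi-isogenies of $\ell$-power degree of a
supersingular elliptic curve in characteristic $p$. For suitable $\ell$,
Behrens and Lawson proved that $\Gamma$ is dense in the Morava stabilizer
group $\MS_2$, or in a subgroup of index $2$ if $p=2$. We determine the error
made by replacing this profinite group with $\Gamma$. For all odd $p$ we prove
Behrens's conjecture that there is a cofiber sequence
$D_{K(2)}Q(\ell)\to S_{K(2)}\to Q(\ell)_{K(2)}$. For $p=2$ we show that the
conjecture is false as stated, and that it becomes true after a Galois twist.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ and $\ell$ be distinct primes. Let $C$ be a supersingular elliptic
curve over $\FF_p$ whose Frobenius $\pi$ satisfies $\pi^2=-p$. Its
endomorphisms over $\br{\FF}_p$ form a maximal order $\OO$ in the quaternion
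algebra $D$ ramified at $p$ and $\infty$. The Morava stabilizer group
$\MS_2=(\OO\otimes\ZZ_p)^\times$ contains the group
$\Gamma=\OO[1/\ell]^\times$. With $\Gal=\Gal(\FF_{p^2}/\FF_p)$, put
\[
\Gamma_{\Gal}=\Gamma\rtimes\Gal\ \subset\ \GG_2=\MS_2\rtimes\Gal ,
\]
and let $\td{\GG}_2$ be the closure of $\Gamma_{\Gal}$.

Behrens and Lawson \cite[Theorem 0.1, Corollary 0.3]{BL} prove that the closure
of $\Gamma$ contains all elements of reduced norm $1$. They deduce that it is
all of $\MS_2$ if $p$ is odd and $\ell$ topologically generates
$\ZZ_p^\times$. If $p=2$ and $\ell\equiv\pm3\pmod 8$, it consists of the
elements whose norm is $1$ or $\ell$ modulo $8$. \emph{We impose these
conditions on $\ell$ when $p\le 3$.} For $p\ge5$ the prime $\ell$ is arbitrary.

Density means that $\Gamma_{\Gal}$ and $\td{\GG}_2$ have the same invariants on
every discrete module. Our purpose is to compare their homotopy invariants.
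Let $E$ be the Morava $E$-theory of the formal group of $C$ over $\FF_{p^2}$,
and consider the unit map
\[
\eta\colon\ \td S=E^{h\td{\GG}_2}\longrightarrow Q=E^{h\Gamma_{\Gal}} .
\]
Behrens \cite{Buildings} identified $Q$ with the $K(2)$-localization of the
spectrum $Q(\ell)$ built from $\mathit{TMF}$ and $\mathit{TMF}_0(\ell)$. (He
works over $\br{\FF}_p$. Taking fixed points for the square of the Frobenius
gives the description above.) Write $D_{\td S}$ for the dual in $K(2)$-local
$\td S$-modules.

\begin{thm}\label{thm:odd}
If $p$ is odd, then
\begin{equation}\label{eq:conj}
D_{\td S}Q\xrightarrow{\ D\eta\ }\td S\xrightarrow{\ \eta\ }Q
\end{equation}
extends to a cofiber sequence of $\td S$-modules. In particular, when $\ell$
topologically generates $\ZZ_p^\times$, there is a cofiber sequence
\[
D_{K(2)}Q(\ell)\xrightarrow{\ D\eta\ }S_{K(2)}\xrightarrow{\ \eta\ }
Q(\ell)_{K(2)} .
\]
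\end{thm}

For $p=2$, the spectrum $\td S$ is a quadratic Galois extension of $S_{K(2)}$.
Let $\sigma$ be its nontrivial automorphism, and let $\sigma^*Q$ denote $Q$
regarded as an $\td S$-algebra through $\eta\sigma$.

\begin{thm}\label{thm:two}
Let $p=2$.
\begin{enumerate}
\item The sequence
$D_{\td S}(\sigma^*Q)\xrightarrow{D(\eta\sigma)}\td S\xrightarrow{\eta}Q$
extends to a cofiber sequence of $\td S$-modules. On underlying spectra, it is
the sequence \eqref{eq:conj} with $D\eta$ replaced by $\sigma\circ D\eta$.
\item The sequence \eqref{eq:conj} does not extend to a cofiber sequence, even
of spectra.
\end{enumerate}
\end{thm}

These theorems settle Conjecture 1.6.1 of \cite{Buildings}, which asserts that
\eqref{eq:conj} is a cofiber sequence at every prime $p$, for $\ell$ as in the
density theorem. The positive statements come from a theorem in which
$E$-theory plays no part. Let $\Delta=\Gamma_{\Gal}/\pm\ell^{\ZZ}$, and let
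$G$ be the quotient of $\td{\GG}_2$ by the closure of $\pm\ell^\ZZ$. For odd
$p$ put $\Delta'=\Delta$. For $p=2$ let $\Delta'$ be the conjugate of $\Delta$
by an element of $\GG_2\setminus\td{\GG}_2$. Let $A$ and $A'$ be the continuous
$G$-spectra coinduced from the $p$-complete sphere $\one$ along $\Delta\to G$
and $\Delta'\to G$.

\begin{thm}\label{thm:sphere}
The unit of $A$ and the dual of the unit of $A'$ extend to a cofiber sequence
$(A')^\vee\to\one\to A$ of continuous $G$-spectra.
\end{thm}

The following consequence extends the density statement to all cohomological
degrees.

\begin{cor}\label{cor:les}
Let $p\ge5$ and let $M$ be a discrete $\FF_p[\td{\GG}_2]$-module. There is a
long exact sequence, natural in $M$,
\[
\cdots\to H_{4-n}(\Gamma_{\Gal};M)\to H^n_c(\td{\GG}_2;M)
\xrightarrow{\mathrm{res}} H^n(\Gamma_{\Gal};M)\to
H_{3-n}(\Gamma_{\Gal};M)\to\cdots .
\]
\end{cor}

Behrens attributes the idea behind the conjecture to Mahowald. He proved the
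case $p=3$, $\ell=2$ in \cite{Modular}, reinterpreting the resolution of
Goerss, Henn, Mahowald, and Rezk \cite{GHMR}. In \cite{Buildings} he stated an
intention to treat a version of the case $p>3$. We know of no proof in the
literature of any further case, and the later paper \cite{BO} still lists the
statement as a conjecture. The density theorem, which we use as an input, was
extended to higher heights by Naumann \cite{Naumann}. Our null-homotopies
depend on choices, and we do not produce a canonical one.

The group $G$ has dimension $3$ and $\Delta$ acts on a tree, so
Theorem~\ref{thm:sphere} resembles a Heegaard splitting. Several of the
ingredients have precedents. Gorbounov, Siegel, and Symonds \cite{GSS} studied
the cohomology of $\MS_2$ at $p=3$ through the relation module of a dense free
product. The dual of $E$ was computed by Strickland \cite{Strickland}, and its
equivariant structure by Beaudry, Goerss, Hopkins, and Stojanoska \cite{BGHS}
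and by Clausen \cite{Clausen}. The twist at $p=2$ parallels the two
non-conjugate finite subgroups at the ends of the duality resolution
\cite{Beaudry}.

Section~\ref{sec:tree} contains the arithmetic needed to handle $p$-torsion
when $p\le3$. Section~\ref{sec:spectra} treats continuous $G$-spectra and their
relation to the $K(2)$-local category. In Section~\ref{sec:criterion} we reduce
Theorem~\ref{thm:sphere} to a condition on elementary abelian subgroups. We
verify it and deduce the other results in Section~\ref{sec:proofs}.

\section{Quasi-isogenies and the Bruhat--Tits tree}\label{sec:tree}

Put $D_p=D\otimes\QQ_p$ and $\OO'=\OO[1/p\ell]$. Sending the generator of
$\Gal$ to $\pi$ identifies $\GG_2$ with $D_p^\times/\langle-p\rangle$, and
$\Delta$ with $\OO'^\times/\ZZ[1/p\ell]^\times$. Let $Z$ be the closure of
$\pm\ell^\ZZ$ in $\ZZ_p^\times$, so that $G=\td{\GG}_2/Z$. By \cite{BL}, the
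map
\[
G\longrightarrow \br G=D_p^\times/\QQ_p^\times
\]
has open image and a central kernel of order at most $2$. For $p=3$ it is an
isomorphism. For $p=2$ it identifies $G$ with the index $2$ subgroup of
elements whose norm is $1$, $2$, $\ell$, or $2\ell$ modulo squares.

Let $T$ be the barycentric subdivision of the Bruhat--Tits tree of
$PGL_2(\QQ_\ell)$. Since $D$ is definite, $\Delta$ embeds in $SO(3)$ and acts
on $T$ with finite stabilizers and finite quotient. Letting $\Delta'$ act
through its isomorphism with $\Delta$, we obtain profinite graphs
\[
X=G\times_\Delta T,\qquad X'=G\times_{\Delta'}T .
\]
Their sets of vertices $X_0,X_0'$ and of edges $X_1,X_1'$ are finite unions of
orbits $G/F$ with $F$ finite. For $p\le 3$ put $\br X=\br G\times_\Delta T$.
This is $X$ if $p=3$. If $p=2$ it is $X\sqcup X'$, and elements outside $G$
exchange the two parts. A point $[g,t]\in\br X$ is fixed by a subgroup $H$
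exactly when $g^{-1}Hg$ lies in $\Delta$ and fixes $t$.

A nontrivial element of $\br G$ lies in $\br K=K^\times/\QQ_p^\times$ for a
unique quadratic subfield $K$ of $D_p$. The map $z\mapsto z/\bar z$ gives
$\br K\cong\mu\times\ZZ_p$, where $\mu$ is the group of roots of unity of
norm $1$ in $K$. Thus $G$ has no $p$-torsion for $p\ge5$. An element of order
$p=3$ has $K\cong\QQ_3(\sqrt{-3})$ and centralizer $\br K$.

For $p=2$, an involution in $G$ is represented by an $x$ with $x^2=-a$, for a
unique $a\in\{1,2,\ell,2\ell\}$. Its centralizer in $\br G$ is
$\br K\rtimes\ZZ/2$. The elements of the centralizer outside $\br K$ are
involutions, represented by quaternions anticommuting with $x$. In particular,
a four-group $\ZZ/2\times\ZZ/2$ is its own centralizer. An involution in
$\Delta$ has a representative in $\OO'$ whose square is $-1$, $-2$, $-\ell$,
or $-2\ell$. These numbers are distinct modulo squares in $\QQ_2$, so
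\begin{equation}\label{eq:integral}
\text{if the class of $x$ lies in $\Delta$, then } x\in\OO'.
\end{equation}

\begin{lem}\label{lem:four}
If $p=2$ and $V\subset G$ is a four-group, then $\br X^V$ is a single vertex.
\end{lem}

\begin{proof}
Represent generators of $V$ by anticommuting elements $x,y$ with $x^2=-a$ and
$y^2=-b$ as above. The quaternion algebra $(-a,-b)_\QQ$ ramifies at $2$ and
$\infty$ and at no prime other than $2$ and $\ell$. By reciprocity it splits at
$\ell$, so it is $D$. Its standard generators generate a maximal
$\ZZ[1/2\ell]$-order, and for $p=2$ all of these are conjugate to $\OO'$. After
conjugating $V$ in $\br G$, we may therefore assume that $x$ and $y$ generate
$\OO'$.

If $g^{-1}Vg\subset\Delta$, then \eqref{eq:integral} shows that $g$ normalizes
$\OO'$. Automorphisms of an Azumaya algebra over a principal ideal domain are
inner, so $g\in\Delta$. Hence $\br X^V=T^V$, a nonempty subtree. The stabilizer
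in $PGL_2(\QQ_\ell)$ of an edge of $T$ is an extension of $\FF_\ell^\times$ by
a pro-$\ell$ group. It contains no four-group, so $T^V$ has no edges.
\end{proof}

Let $H\subset G$ have order $p$. Define $a$ as above if $p=2$, and put $a=3$
if $p=3$. We call $H$ \emph{split}, \emph{inert}, or \emph{ramified} according
to the behavior of $\ell$ in $\QQ(\sqrt{-a})$. For $p=3$ it is always inert.
For $p=2$, one of the cases $a=1,2$ is split and the other is inert.

\begin{lem}\label{lem:fixed}
Let $H\subset G$ have order $p$.
\begin{enumerate}
\item If $H$ is split, then $\br X^H$ is the solenoid $\ZZ_2\times_\ZZ\RR$, and
it lies entirely in $X$ or entirely in $X'$.
\item If $H$ is inert, then $X^H$ and $X'^H$ consist of vertices. A subgroup
$\Pi\cong\ZZ_p$ of the centralizer of $H$ acts simply transitively on each.
\item If $H$ is ramified, then $X^H$ and $X'^H$ consist of vertices, and are
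exchanged by an element of $\br K$. We have
\[
W=N_G(H)/H\cong(\mu'\times\Pi)\rtimes\ZZ/2,
\]
where $|\mu'|\in\{1,3\}$, $\Pi\cong\ZZ_2$, and $\ZZ/2$ acts by inversion. Each
of $X^H$ and $X'^H$ is a finite union of $W$-orbits with finite stabilizers,
exactly one of which has stabilizers of even order.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $(p,a)$ is $(3,3)$, $(2,1)$, or $(2,2)$. The ring of
integers of $\QQ(\sqrt{-a})$ embeds in $\OO$. Let $R\subset\OO'$ be obtained
from it by inverting $p\ell$. After conjugating in $\br G$, we may assume that
$K=R\otimes\QQ_p$. If $g^{-1}Hg\subset\Delta$, then $g^{-1}Rg\subset\OO'$. This
follows from \eqref{eq:integral} for $p=2$, and by applying $z\mapsto z/\bar z$
to a generator of $H$ for $p=3$.

The elements of $\OO'$ intertwining two embeddings of the \'etale algebra $R$
form an invertible $R$-module, any generator of which is a unit of $\OO'$.
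Since $R$ is principal, we get $g\in\br K\Delta$. Therefore
\[
\br X^H=\br K\times_{\br K\cap\Delta}T^H,\qquad
\br K\cap\Delta=R^\times/\ZZ[1/p\ell]^\times .
\]
The roots of unity in $R$ and the prime over $p$ generate $\mu$, which has
order $6$, $4$, or $2$ respectively.

If $\ell=\lambda\bar\lambda$ splits, then $T^H$ is a line, translated by
$\lambda$, and $\br K\cap\Delta=\mu\times\lambda^\ZZ$. Elements of $\mu$ have
norm $1$ or $2$ modulo squares, while $\lambda$ has norm $\ell$. Thus $\lambda$
is not a square in $\br K/\mu\cong\ZZ_2$, and so generates it topologically.
This proves (1). It also shows that $\{1,2,\ell,2\ell\}\cdot\QQ_2^{\times2}$ is
the norm group of this field $K$. Distinct quadratic extensions have distinct
norm groups, so $\br K\not\subset G$ whenever $p=2$ and $H$ is not split.

If $H$ is inert, it has no fixed point on $\mathbb P^1(\FF_\ell)$, so $T^H$ is
one vertex and $\br X^H=\br K/\mu$. This gives (2), with $\Pi=\ZZ_3$ or
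$\Pi=2\ZZ_2$.

If $H$ is ramified, each of its conjugates in $\Delta$ is generated by an
element whose norm has odd $\ell$-adic valuation. Such an element fixes only
the midpoint of one edge of the original tree. Here $K$ does not contain
$\sqrt{-1}$, so $\br K/H\cong\mu'\times\ZZ_2$. Since $\br K\not\subset G$, the
group $W$ is as stated, with $\Pi=2\ZZ_2$. Each $(G/F)^H$ has finitely many
$W$-orbits, because $F$ has finitely many subgroups.

The group $W$ has two conjugacy classes of involutions. Each involution is the
image of a four-group, so it has exactly one fixed point in $X^H\sqcup X'^H$ by
Lemma~\ref{lem:four}. An element of $\br K\setminus G$ exchanges the two
classes, and exchanges $X^H$ with $X'^H$. The fixed points of one class
therefore form one orbit in $X^H$, and those of the other form one orbit in
$X'^H$.
\end{proof}

A noncyclic finite $p$-subgroup of $SO(3)$ contains a four-group, so the two
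lemmas give the following.

\begin{cor}\label{cor:general}
The common stabilizer of a cell of $X$ and a cell of $X'$ has cyclic Sylow
$p$-subgroups. Its order is prime to $p$ unless both cells are vertices.
\end{cor}

\section{Continuous spectra and their duals}\label{sec:spectra}

Put $k=\FF_p$. We call an open normal uniform subgroup $U\subset G$
\emph{small}. We use the following facts \cite{Lazard,DDMS,SW}. Small subgroups
are torsion-free and form a neighborhood basis of the identity. An open uniform
subgroup $U$ is a Poincar\'e duality group of dimension $3$, and $H^*(U;k)$ is
the exterior algebra on the dual of its Lie lattice modulo $p$. The ring
$k[[G]]$ is Noetherian and semiperfect. Each open subgroup of $G$ has finitely
many conjugacy classes of finite subgroups. Since the adjoint representation is
special orthogonal, $G$ acts trivially on $H^3(U;k)$ for small $U$.

A \emph{continuous $G$-spectrum} is a $p$-complete hypersheaf of spectra $M$ on
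the site of finite continuous $G$-sets. Its value on $G/U$ is written $M^{hU}$,
and its underlying spectrum is $|M|=\colim_U M^{hU}$. Spheres, colimits, and
smash products $\otimes$ are $p$-completed. This category is the localization
of presheaves of spectra at the maps inverted by $|-|$. We write $\one$ for its
unit, $M^\vee$ for the internal dual, and $\Map$ for mapping spectra. The
object $M_k=M\otimes k$ lies in the derived category of discrete
$k[G]$-modules, which we grade cohomologically.

For a profinite $G$-set $P=\lim P_i$, put $\one^P=\colim\one^{P_i}$. Then
$(\one^P)_k$ is the module $\CC(P)$ of continuous functions $P\to k$. For a
finite subgroup $F$, the objects $\one^{G/F}$ and $\CC(G/F)$ are coinduced:
\begin{equation}\label{eq:coind}
\Map(M,\one^{G/F})=\Map(|M|,S^0)^{hF},\qquad
\Map(M,\CC(G/F))=\Map(|M|,k)^{hF}.
\end{equation}
Put $A^i=\one^{X_i}$ and $B_i=(\one^{X'_i})^\vee$. Since $T$ is contractible,
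$A=(\one^G)^{h\Delta}$ and $B=(A')^\vee$ lie in cofiber sequences
\[
A\to A^0\to A^1,\qquad B_1\to B_0\to B .
\]
The maps in Theorem~\ref{thm:sphere} will be called $\beta\colon B\to\one$ and
$\alpha\colon\one\to A$.

Let $J=\Map(\one^G,\one)=\lim_U\one^{hU}$, the limit being taken along
transfers. A finite subgroup $F$ acts on $J$ through the isomorphisms
$F\cong UF/U$.

\begin{lem}\label{lem:J}
\begin{enumerate}
\item We have $J\simeq S^{-3}$. If $M$ is killed by a power of $p$ and $|M|$
has finite homotopy groups, then multiplication gives an equivalence
$J\otimes|M|\to\lim_U M^{hU}$.
\item For finite $F$ we have
$(\one^{G/F})^\vee\simeq\colim_U\Ind_{UF}^G J$, where $U$ acts trivially on
$J$. Moreover,
\[
(\one^{G/F})^\vee\otimes k\simeq\underline{\RHom}(\CC(G/F),k)
\simeq\CC(G/F)[-3].
\]
For $F_1\subset F$, the dual of pullback along $G/F_1\to G/F$ is summation
over the fibers.
\end{enumerate}
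\end{lem}

\begin{proof}
For a finite $p$-primary module $N$, Poincar\'e duality shows that the limit of
$H^s(U;N)$ along corestrictions is $N$ for $s=3$, and is zero otherwise. The
descent spectral sequences for $M^{hU}$ consist of finite groups and vanish for
$s>3$. Their limit gives $\pi_n\lim_U M^{hU}\cong\pi_{n+3}|M|$, naturally for
maps defined over any open subgroup. Applying this to the tower $\one/p^m$
gives $J\simeq S^{-3}$. Every element of $\pi_*|M|$ is represented by a map
from a sphere over some open subgroup, so naturality proves (1).

For (2), fix a small $U_0$ and put $K=U_0F$. As a $U_0$-set, $K/F$ is $U_0$.
The $U_0$-fixed points of $(\one^{K/F})^\vee$ are therefore $J$, and the module
structure gives a $K$-map $\one^{K/F}\otimes J\to(\one^{K/F})^\vee$. For
$U\subset U_0$, the $U$-fixed points of the target consist of one copy of $J$
for each element of $U_0/U$. Passing to the colimit shows that the map is an
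equivalence. Now induce to $G$. The same argument works over $k$, and (1)
compares the two answers. The last assertion follows from
$\CC(K/F_1)=\CC(K/F)\otimes\CC(F/F_1)$ by dualizing the finite-dimensional
factor.
\end{proof}

The next lemma is a case of the linearization theorem of Clausen
\cite{Clausen}. For groups with elementary abelian Sylow subgroups it is due to
\cite{BGHS}. We include a proof by compactness.

\begin{lem}\label{lem:linear}
Let $F$ be a finite subgroup of $\Delta$ or $\Delta'$, and let $\rho$ be the
real representation given by $F\subset SO(3)$. Then $J\simeq S^{-\rho}$ as
spectra with $F$-action.
\end{lem}

\begin{proof}
By conjugation we may take $F\subset\Delta$. Choose an $F$-stable lattice $L$
in the pure quaternions of $D$, so that $\rho=L\otimes\RR$. For large $r$ the
groups $U_r=\exp(p^rL\otimes\ZZ_p)$ are uniform and normalized by $F$, and they
form a neighborhood basis. Put $S_n=\tau_{\le n}(S^0/p^n)$. Let
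\[
\Omega_{r,n}\subset\pi_0(S^\rho\otimes S_n)^{hU_rF}
\]
be the finite set of classes with nonzero image in $H^3(U_r;k)$. Corestriction
is an isomorphism on $H^3$, so these sets form an inverse system. An element of
their limit lifts to a class in $\pi_0(S^\rho\otimes J)^{hF}$ which generates
$\pi_0(S^\rho\otimes J)\cong\ZZ_p$, and such a class is the required
equivalence. It thus suffices to prove that, for each $n$, the set
$\Omega_{r,n}$ is nonempty for all large $r$.

Collapsing the complement of a small ball about the origin gives an
$F$-equivariant map $(\rho/L)_+\to S^\rho$ of degree one. It defines a class in
$\pi_0(S^\rho\otimes S_n)^{h(L\rtimes F)}$. With finite $p$-primary
coefficients, the cohomology of $L$ is the colimit of that of the groups
$L/p^m$. Our class therefore comes from $(L/p^m)\rtimes F$ for some $m$. After
enlarging $m$, its image in $H^3(L/p^m;k)$ is a product of three independent
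classes of degree one. For large $r$, the Campbell--Hausdorff formula shows
that $\exp(p^rx)\mapsto x$ is an $F$-equivariant surjective homomorphism
$U_r\to L/p^m$. The pullback of our class lies in $\Omega_{r,n}$.
\end{proof}

From now on, smash products involving $\td S$-modules are $K(2)$-localized.

\begin{lem}\label{lem:Psi}
There is a symmetric monoidal, colimit-preserving functor $\Psi$ from
continuous $G$-spectra to $K(2)$-local $\td S$-modules with the following
properties.
\begin{enumerate}
\item There is a natural $\td{\GG}_2$-equivariant equivalence
$E\otimes_{\td S}\Psi M\simeq E\otimes|M|$.
\item As $\td S$-algebras, $\Psi A\simeq Q$. If $p=2$, then
$\Psi A'\simeq\sigma^*Q$.
\item The natural map $\Psi(M^\vee)\to D_{\td S}\Psi M$ is an equivalence for
$M=A$ and $M=A'$.
\end{enumerate}
\end{lem}

\begin{proof}
Devinatz and Hopkins \cite{DH} construct a commutative $\td S$-algebra $E(P)$,
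functorial in the finite $G$-set $P$, whose value on an orbit is the spectrum
of homotopy fixed points of $E$ for the stabilizer in $\td{\GG}_2$. By Galois
theory \cite[Section 5.4]{Rognes}, $E(P)$ is dualizable,
$E\otimes_{\td S}E(P)\simeq E^P$, and $E$ is faithful over $\td S$. Hence
$P\mapsto D_{\td S}E(P)$ is symmetric monoidal. Its colimit-preserving
extension to presheaves of spectra satisfies (1). By faithfulness, it factors
through a functor $\Psi$ on continuous $G$-spectra.

By \cite{DH} we have $\Psi(\one^G)=E^{hZ}$ and
$\Psi(\one^{G/F})=(E^{hZ})^{hF}$ for finite $F$. Thus
$\Psi A=(E^{hZ})^{h\Delta}$. The inclusion $\pm\ell^\ZZ\to Z$ is a finite
extension of a dense inclusion $\ZZ\to\ZZ_p$. It therefore induces an
isomorphism on cohomology with finite $p$-primary coefficients, and
$E^{hZ}\simeq E^{h(\pm\ell^\ZZ)}$. This gives $\Psi A=Q$. The element
conjugating $\Delta$ to $\Delta'$ acts on $\td S$ as $\sigma$, which completes
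(2).

It suffices to prove (3) for $M=\one^{G/F}$. Base change to $E(G/U)$ is
faithful, commutes with duals, and corresponds to restriction to $U$. We may
thus replace $G$ by a small subgroup and $F$ by the trivial group. The map is
then the multiplication map
\[
J\otimes E^{hZ}\longrightarrow\lim_U E(G/U).
\]
Here $P\mapsto E(P)$ is a continuous $G$-spectrum, being the value on $\td S$
of the right adjoint of $\Psi$. After smashing with a finite complex of type
$2$, its underlying spectrum agrees with $E^{hZ}$ and has finite homotopy
groups, since the descent spectral sequence has finite entries and a horizontal
vanishing line on some page. Now apply Lemma~\ref{lem:J}(1).
\end{proof}

\section{A cohomological criterion for exactness}\label{sec:criterion}

Put $\br A=\fib(\alpha)$. A \emph{lift} will mean a map
$\phi\colon B_k\to\br A_k$ in the derived category whose composite with
$\br A_k\to k$ is $\beta_k$.

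\begin{prop}\label{prop:lift}
Lifts exist. If some lift is an isomorphism, then Theorem~\ref{thm:sphere}
holds.
\end{prop}

\begin{proof}
We will show that
\begin{equation}\label{eq:hurewicz}
\pi_0\Map(B,A)=0,\qquad
\pi_1\Map(B,A)\to\pi_1\Map(B,A_k)\ \text{ is onto.}
\end{equation}
The first statement makes $\alpha\beta$ null, so lifts exist. The second shows
that every null-homotopy of $\alpha_k\beta_k$ comes from one of $\alpha\beta$.
Every lift is then induced by a map $B\to\br A$ over $\one$. The underlying
spectra are $p$-complete and bounded below, so this map is an equivalence if
the lift is an isomorphism.

The spectrum $\Map(B,A)$ has a finite filtration with quotients
$\Sigma^{-i-j}\Map(B_j,A^i)$, for $i,j\in\{0,1\}$. By \eqref{eq:coind} and
Lemmas~\ref{lem:J} and~\ref{lem:linear}, a pair of orbits $G/F\subset X_i$ and
$G/F'\subset X'_j$ contributes to $\Map(B_j,A^i)$ the summand
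\begin{equation}\label{eq:mackey}
\lim_U\ \prod_{z\in F\backslash G/UF'}(S^\rho)^{hF_z}.
\end{equation}
Here the stabilizer $F_z\subset F$ acts through an injection into
$UF'/U\cong F'$. For $A_k$, replace $S^\rho$ by $S^\rho\otimes k$. By
compactness, once $U$ is small enough every $F_z$ fixes a point of $G/F'$, so
Corollary~\ref{cor:general} applies to it.

The map $(S^\rho)^{hF_z}\to(S^\rho\otimes k)^{hF_z}$ is a retract of the
corresponding map for a Sylow $p$-subgroup $H$ of $F_z$. If $H=1$, the source
is $3$-connective and the cofiber is $4$-connective. Otherwise $i=j=0$, the
group $H$ is cyclic, and $\rho$ is the sum of a trivial line and a faithful
complex character. The Segal conjecture \cite{Carlsson} and the tom Dieck
splitting give
\[
(S^\rho)^{hH}\simeq\bigoplus_{H'\subset H}\bigl(S^{\rho^{H'}}\bigr)_{h(H/H')},
\]
which is $1$-connective. The inclusion $S^1\to S^\rho$ of the fixed circle maps
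to the Euler class of the character, which generates
$\pi_1(S^\rho\otimes k)^{hH}=H^2(H;k)$.

After the shift by $-i-j$, therefore, the source always has $\pi_0=0$ and the
cofiber always has $\pi_1=0$. All homotopy groups in these towers are finitely
generated $\ZZ_p$-modules, so there are no $\lim^1$ terms. This proves
\eqref{eq:hurewicz}.
\end{proof}

Formula \eqref{eq:mackey} with coefficients in $k$ also gives
\begin{equation}\label{eq:ext}
\Ext^n_G(\CC(X'_j),\CC(X_i))=0\qquad\text{for } n>0,\ (i,j)\ne(0,0).
\end{equation}

Since $\Delta$ and $\Delta'$ are dense in $G$, we have
$H^0(A_k)=H^0(A'_k)=k$. Hence $\br A_k$ has cohomology only in degree $2$. The
same holds for $B_k$, and likewise for $(A^\vee)_k$. Indeed, $B_k$ lies in
degrees $2$ and $3$ by Lemma~\ref{lem:J}, and
$H^3(B_k)=\colim_U\Ext^4_U(H^1(A'_k),k)=0$.

\begin{lem}\label{lem:cancel}
If some lift has a cone of finite injective dimension, then some lift is an
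isomorphism.
\end{lem}

\begin{proof}
Put $\Lambda=k[[G]]$. The Pontryagin dual of $H^2(\phi)$ is a map
$f\colon M\to N$ of finitely generated $\Lambda$-modules. We have
$\RHom_G(\CC(G),k)=k[-3]$. By \eqref{eq:coind}, $\RHom_G(\CC(G),A_k)$ lies in
degrees $0$ and $1$. Untwisting the diagonal action gives
\[
\RHom_G(\CC(G),B_k)=\RHom_G(\CC(G)\otimes A'_k,k)=\Hom_k(|A'_k|,k)[-3].
\]
Both $\br A_k\to k$ and $B_k\to k$ thus induce isomorphisms on
$\Ext^n_G(\CC(G),-)$ for $n\ge3$. It follows that $\Ext^i_\Lambda(f,\Lambda)$
is an isomorphism for $i\ge1$.

Choose an exact sequence
\[
0\to P'\to M\oplus P\xrightarrow{(f,b)}N\to0
\]
with $P$ finitely generated projective. Then $P'$ has finite projective
dimension and $\Ext^{>0}_\Lambda(P',\Lambda)=0$, so $P'$ is projective. The
extension splits after pullback along $f$, and $\Ext^1_\Lambda(f,P')$ is
injective, so it is already split. We obtain an isomorphism
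\[
\begin{pmatrix}f&b\\c&d\end{pmatrix}\colon M\oplus P\to N\oplus P'.
\]

We claim that $P\cong P'$. For a small $U$, let $\chi$ be the Euler
characteristic of $H^*(U;-)$ in the Grothendieck group of finite
$k[G/U]$-modules. The Brauer character of $\chi(k)$ is $\det(1-g)$ on the
coadjoint representation. It vanishes, since an element of $SO_3$ has $1$ as an
eigenvalue. Hence $\chi(\br A_k)=-\chi(A_k)$, while Lemma~\ref{lem:J} gives
$\chi(B_k)=-\chi(A'_k)$. These agree for odd $p$. For $p=2$, take $U$ normal in
$\br G$, so that they differ by an automorphism of $G/U$. They again agree: $G$
is an extension of the symmetric group $\Sigma_3$ by a pro-$2$ group, so its
two simple modules are distinguished by their dimensions. It follows that the
coinvariants $P_U$ and $P'_U$ are projective $k[G/U]$-modules with the same
composition factors. They are therefore isomorphic, and so are $P$ and $P'$.

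We finish with the usual stable range argument. The map $(c,d)$ is onto, and
modulo their radicals $P$ and $P'$ are isomorphic semisimple modules. Modulo
radicals, we can thus map the kernel of $d$ isomorphically to a complement of
the image of $d$ lying in the image of $c$. By projectivity there is a
$t\colon P\to M$ such that $d+ct$ is an isomorphism. Row and column operations
show that
\[
f-(b+ft)(d+ct)^{-1}c\colon M\to N
\]
is an isomorphism. It differs from $f$ by a map factoring through a projective.
Since $\Ext^2_G(\CC(G),k)=0$, its dual is again a lift.
\end{proof}

The hypothesis of Lemma~\ref{lem:cancel} can be tested on finite subgroups, by
the tensor induction method of Serre \cite{Serre}. Compare also \cite{Henn}.

\begin{lem}\label{lem:detect}
Let $K\subset G$ be an open pro-$p$ subgroup and $M$ a bounded complex of
discrete $k[K]$-modules. Let $e\in H^*(K;k)$ be homogeneous, of even degree if
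$p$ is odd.
\begin{enumerate}
\item If $H^*(F;M)$ is bounded for all finite $F\subset K$, then so is
$H^*(K;M)$.
\item If $H^*(F;M)[e^{-1}]=0$ for all finite $F\subset K$, then
$H^*(K;M)[e^{-1}]=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a small $U\subset K$, the module $k$ has a finite resolution by finite
sums of copies of $\CC(U)$. Tensor induction turns it into a finite resolution
of $k$ over $K$. Each term $N$ is the module of sections of an equivariant
vector bundle on the profinite $K$-set $P$ of $U$-maps $K\to U$. As $U$ acts
freely on $P$, the stabilizers $K_x$ are finite. Since cohomology commutes with
filtered colimits, $H^n(K;M\otimes N)$ is the group of sections of a sheaf on
$K\backslash P$ with stalks $H^n(K_x;M\otimes N_x)$. Each fiber $N_x$ is a
finite iterated extension of trivial modules, and the $K_x$ fall into finitely
many conjugacy classes. Both assertions follow for each $M\otimes N$, and hence
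for $M$.
\end{proof}

A nontrivial elementary abelian $p$-subgroup $H\subset G$ has order $p$ or is a
four-group. In the first case let $e_H$ generate $H^2(H;k)$. In the second let
$e_H$ be the product of the three nonzero classes in $H^1(H;k)$. Thus $e_H$
vanishes on proper subgroups. Put
\[
\Phi_HM=H^*(H;M)[e_H^{-1}],\qquad R_H=\Phi_Hk .
\]
Passing to the colimit from finite sets gives
$\Phi_H\CC(P)=\CC(P^H)\otimes R_H$.

\begin{prop}\label{prop:criterion}
Suppose that there is a lift $\phi$ such that $\Phi_H\phi$ is an isomorphism
for every nontrivial elementary abelian $p$-subgroup $H\subset G$. Then
Theorem~\ref{thm:sphere} holds.
\end{prop}

\begin{proof}
Let $M$ be the cone of $\phi$. If $|H|=p$, then $e_H$ acts bijectively on
$H^*(H;M)$ in high degrees, so $H^*(H;M)$ is bounded. If $H$ is a four-group,
the Gysin sequences of its three subgroups of order $2$ now show that $e_H$
acts bijectively in high degrees, with the same conclusion.

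For a finite $p$-group or a pro-$p$ group, bounded cohomology is equivalent to
finite injective dimension. By Chouinard's theorem \cite{Chouinard}, a module
over a finite group is projective, or equivalently injective, if its
restrictions to all elementary abelian subgroups are. So $H^*(F;M)$ is bounded
for all finite $p$-subgroups $F$. By Lemma~\ref{lem:detect}, $M$ has finite
injective dimension over a Sylow subgroup of $G$, and therefore over $G$ by the
transfer. Apply Lemma~\ref{lem:cancel} and Proposition~\ref{prop:lift}.
\end{proof}

To use this criterion we need to know that $\beta$ survives localization.
Suppose that $H$ fixes a vertex $y$ of $X'$, and let $U$ be small. The
centralizer $U^H$ is isomorphic to $\ZZ_p$ if $|H|=p$, and is trivial if $H$ is
a four-group. The characteristic function of $Uy$ gives a class
\[
\theta_y\in H^0(UH;\CC(X_0'))=H^3(UH;(B_0)_k).
\]
We use the same name for its images in the cohomology of $B_k$. In
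$\Phi_H(B_0)_k$ it is the characteristic function of $(Uy)^H=U^Hy$.

\begin{lem}\label{lem:fundamental}
The class $\tau=\beta\theta_y\in H^3(UH;k)$ has nonzero image in
$H^*(U^H\times H;k)[e_H^{-1}]$. If $H$ is a four-group, this image is a unit of
$R_H$.
\end{lem}

\begin{proof}
Put $K=UH$ and let $e$ be the inflation of $e_H$ along $K\to K/U=H$. Let
$H=H_1,\dots,H_r$ represent the conjugacy classes of complements to $U$ in $K$,
and put $P=\coprod K/N_K(H_i)$. A finite subgroup of $K$ which is a complement
has exactly one fixed point in $P$. On any other finite subgroup, $e$ vanishes.
Lemma~\ref{lem:detect}, applied to the cone of $k\to\CC(P)$, gives
\[
H^*(K;k)[e^{-1}]\cong\prod_i H^*(U^{H_i}\times H_i;k)[e^{-1}].
\]
The class $\tau$ factors through $\CC(Uy)=\CC(K/H)$. For $i>1$ the group $H_i$
has no fixed point in $K/H$, so the cohomology of $U^{H_i}\times H_i$ with
these coefficients vanishes after inverting $e$. Hence $\tau$ lies in the first
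factor.

Over $U$, the map $\CC(Uy)[-3]\to k$ is a generator of
$\Ext^3_U(\CC(U),k)\cong H^3(U;k)$, so $\tau|_U\ne0$. The $H^*(H;k)$-linear
edge map $H^*(K;k)\to H^{*-3}(H;k)$ of the Hochschild--Serre spectral sequence
therefore sends $\tau$ to a nonzero scalar. This proves the first assertion.
For a four-group the first factor is $R_H$, and an element which some
$R_H$-linear map $R_H\to R_H$ sends to $1$ is a unit.
\end{proof}

\section{Proof of Theorems~\ref{thm:odd}, \ref{thm:two}, and
\ref{thm:sphere}, and Corollary~\ref{cor:les}}\label{sec:proofs}

Let $\phi$ be any lift, and let $H$ have order $p$. Since $U^H\cong\ZZ_p$,
there is a natural exact sequence
\begin{equation}\label{eq:ses}
0\to H^1(U^H;\Phi_HM)\to H^*(U^H\times H;M)[e_H^{-1}]\to(\Phi_HM)^{U^H}\to0 .
\end{equation}
Suppose that $H$ is inert or ramified. Put $Y=X^H$ and $Y'=X'^H$, and take $U$
so small that $U^H\subset\Pi$. By Lemma~\ref{lem:fixed},
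\[
\Phi_HB_k=\CC(Y')\otimes R_H[-3],\qquad
\Phi_H\br A_k=(\CC(Y)/k)\otimes R_H[-1].
\]
For degree reasons $\Phi_H\phi=\varphi\otimes e_H$, where
$\varphi\colon\CC(Y')\to\CC(Y)/k$ is equivariant for the centralizer of $H$.
Let $\partial\colon(\CC(Y)/k)^{U^H}\to H^1(U^H;k)$ be the connecting map.

\begin{lem}\label{lem:rankone}
\begin{enumerate}
\item If $\delta$ is the characteristic function of a $U^H$-orbit in $Y'$, then
$\partial\varphi(\delta)\ne0$.
\item A $\Pi$-map $\psi\colon\CC(\Pi)\to\CC(\Pi)/k$ is an isomorphism if
$\partial\psi$ is nonzero on $U^H$-invariants.
\end{enumerate}
In particular, if $H$ is inert, then $\Phi_H\phi$ is an isomorphism.
\end{lem}

\begin{proof}
Let the orbit be $U^Hy$. As $U^H$ acts freely on $Y$, we have
$H^1(U^H;\CC(Y)/k)=0$. By \eqref{eq:ses}, the localized class $\phi\theta_y$ is
determined by $\varphi(\delta)$. If $\partial\varphi(\delta)=0$, then
$\varphi(\delta)$ comes from $\CC(Y)^{U^H}$, and \eqref{eq:ses} shows that
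$\phi\theta_y$ comes from the localized cohomology of $A_k[-1]$. Its image
$\beta\theta_y$ then vanishes, contrary to Lemma~\ref{lem:fundamental}.

For (2), write $k[[\Pi]]=k[[t]]$. This is the endomorphism ring of $\CC(\Pi)$,
and $t$ identifies $\CC(\Pi)/k$ with $\CC(\Pi)$. If $\psi$ is not an
isomorphism, it is divisible by $t$. It then lifts to $\CC(\Pi)$, so
$\partial\psi=0$. The last assertion follows from Lemma~\ref{lem:fixed}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere} for $p>2$]
If $p\ge5$, then $G$ has no $p$-torsion. If $p=3$, every nontrivial elementary
abelian $3$-subgroup has order $3$ and is inert. In both cases every lift
satisfies Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere} for $p=2$]
We start with an arbitrary lift $\phi$ and correct it at the ramified
subgroups.

\medskip\noindent
\emph{Claim 1: If $H$ is a four-group or is split, then $\Phi_H\phi$ is an
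isomorphism.}

\smallskip
The set $\br X^H$ is a point or a solenoid. For the solenoid, both the cochain
complex and the complex given by summation over fibers reduce to
\[
\CC(\ZZ_2)\xrightarrow{\lambda-1}\CC(\ZZ_2),
\]
which is onto with kernel $k$. If $\br X^H\subset X$, it follows that
$\Phi_H\br A_k=0$, and also $\Phi_HB_k=0$.

If $\br X^H\subset X'$, then $\Phi_HA_k=0$, so $\Phi_H\phi$ is identified with
$\Phi_H\beta$. Moreover, $\Phi_HB_k$ is free of rank one over $R_H$. For a
four-group it is generated by $\theta_y$, and Lemma~\ref{lem:fundamental}
applies. For split $H$, the map $\Phi_H(B_0)_k\to\Phi_HB_k$ is zero, so
$\theta_y$ lies in the left-hand term of \eqref{eq:ses} for $B_k$.
Lemma~\ref{lem:fundamental} then forces $\Phi_H\beta\ne0$. This suffices,
because $R_H$ is a graded field.

\medskip\noindent
\emph{Claim 2: Let $H$ be ramified, and let $\psi\colon\CC(Y')\to\CC(Y)$ be a
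$W$-map factoring through some $\CC(W)^n$. We can change the lift so as to add
$\psi$ to $\varphi$, without changing $\Phi_{H'}\phi$ for ramified $H'$ not
conjugate to $H$ in $G$.}

\smallskip
An element of $k[[W]]$ fixed by a finite subgroup is a norm from that subgroup.
Hence $\psi$ is a sum of composites
\[
\CC(Y')\xrightarrow{\ q\ }\CC(W)\xrightarrow{\ s_y\ }\CC(Y),
\]
where $s_y$ sums over the fibers of the orbit map $W\to Y$ of a point $y$. It
suffices to treat one of these.

The map $q$ corresponds to a linear functional on $\CC(Y')$. By restriction of
functions this gives an $H$-invariant functional on $\CC(X_0')$, and so a
$G$-map $\CC(X_0')\to\CC(G/H)$. This map induces $q$ on $\Phi_H$. Similarly,
summation over the fibers of the orbit map $G/H\to X_0$ induces $s_y$, since
points not fixed by $H$ cancel in pairs. Coinducing $e_H$, we form the
composite
\[
(B_0)_k=\CC(X_0')[-3]\to\CC(G/H)[-3]\xrightarrow{e_H}\CC(G/H)[-1]
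\to\CC(X_0)[-1]=A^0_k[-1].
\]
The obstructions to promoting it to a map $B_k\to A_k[-1]$ lie in groups
\eqref{eq:ext} with $n=1$ or $2$, so they vanish. Add to $\phi$ the resulting
map $B_k\to A_k[-1]\to\br A_k$. The sum is a lift with the required effect on
$\varphi$. It has no effect on $\Phi_{H'}\phi$, since $(G/H)^{H'}$ is empty and
$H'$ fixes no edges.

\medskip\noindent
\emph{Claim 3: For ramified $H$, some $\psi$ as in Claim 2 makes
$\varphi+\psi$ an isomorphism.}

\smallskip
We use Lemma~\ref{lem:fixed}(3). Let $N\subset\CC(Y)$ be the module of
$\mu'$-invariant functions supported on the orbit with stabilizers of even
order. As a $\Pi$-module, $N\cong\CC(\Pi)$. The functions on the other orbits
form an injective $W$-module. So does the summand on which $\mu'$ acts
nontrivially, because over $\FF_4$ it is induced from an injective
$(\mu'\times\Pi)$-module. Thus
\[
\CC(Y)=N\oplus I,\qquad\text{and similarly}\qquad\CC(Y')=N'\oplus I',
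\]
where $I$ and $I'$ are summands of some $\CC(W)^n$. An element of $\br K$
carries $Y$ to $Y'$, so $I'$ is the twist of $I$ by an automorphism of $W$. The
simple $W$-modules are distinguished by their dimensions. Hence $I$ and $I'$
have isomorphic socles, and $I\cong I'$.

The constants project injectively to $N$. Since $I$ is injective, we may
replace $N$ by the graph of a map $N\to I$ and assume that $N$ contains the
constants. Write
\[
\varphi=\begin{pmatrix}\varphi_{00}&\varphi_{01}\\
\varphi_{10}&\varphi_{11}\end{pmatrix}\colon N'\oplus I'\to N/k\oplus I .
\]
Take $\delta$ as in Lemma~\ref{lem:rankone}(1), supported on the distinguished
orbit in $Y'$, and let $\delta'\in N'$ be the sum of its $\mu'$-translates. As
$|\mu'|$ is odd and $\partial$ vanishes on the invariants of $I$, we have
$\partial\varphi_{00}(\delta')=\partial\varphi(\delta)\ne0$. By
Lemma~\ref{lem:rankone}(2), $\varphi_{00}$ is an isomorphism. Claim 2 allows us
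to change $\varphi_{11}$ arbitrarily. Choose it so that
$\varphi_{11}-\varphi_{10}\varphi_{00}^{-1}\varphi_{01}$ is an isomorphism
$I'\to I$. This proves Claim 3.

\medskip
Make this correction for each of the finitely many conjugacy classes of
ramified subgroups. Claim 1 and Lemma~\ref{lem:rankone} hold for every lift, so
the result satisfies Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:les}]
Tensor the triangle $B_k\to k\to A_k$ with
$M'=M^{hZ}\simeq M^{h(\pm\ell^\ZZ)}$, and take $G$-cohomology. By Shapiro's
lemma, the second map becomes restriction from $\td{\GG}_2$ to
$\Gamma_{\Gal}$. The stabilizers in $\Delta$ have order prime to $p$, so
Lemma~\ref{lem:J} gives $B_k=\CC(G)_{h\Delta}[-3]$. The first term is therefore
$M'_{h\Delta}[-3]$. Poincar\'e duality for the central subgroup $\pm\ell^\ZZ$
identifies this with $M_{h\Gamma_{\Gal}}[-4]$.
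\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd} and Theorem~\ref{thm:two}(1)]
Apply the functor $\Psi$ of Lemma~\ref{lem:Psi} to Theorem~\ref{thm:sphere}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(2)]
Suppose that there is an equivalence of spectra
$f\colon\Psi(A^\vee)\to\Psi\br A$ whose composite to $\td S$ is $D\eta$. For an
$\td S$-module $M$ we have $\td S\otimes M\simeq M\oplus\sigma^*M$. The
$\td S$-linear extension of $f$ is thus a map
\[
(f_1,f_2)\colon\Psi(A^\vee)\oplus\Psi B\to\Psi\br A .
\]
It is a split surjection, being the equivalence $\td S\otimes f$ followed by a
projection. Since $D\eta$ is already linear, the composite to $\td S$ is
$(D\eta,0)$. Hence $f_2$ factors through $\Psi(\Sigma^{-1}A)$.

Choose a conjugate $Q_8\subset\MS_2$ of the quaternion subgroup of $\OO^\times$
such that $V=Q_8/\pm1$ lies in $\Delta'$. By Lemma~\ref{lem:four}, $X^V$ is
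empty, so
\begin{equation}\label{eq:vanish}
\Phi_VA_k=0=\Phi_V(A^\vee)_k .
\end{equation}

Since $E$ is even, the truncation $\tau_{[0,1]}$ of an $E$-module is a complex
of $\pi_0E$-modules. We may therefore define an additive functor from
$\td S$-modules to the derived category of $\FF_4[Q_8]$ by
\[
\Theta M=\tau_{[0,1]}(E\otimes_{\td S}M)\otimes^L_{\pi_0E}\FF_4 .
\]
Let $M$ be one of $A^\vee$, $B$, $\br A$, and $\Sigma^{-1}A$. By the homology
calculation before Lemma~\ref{lem:cancel}, $|M|$ is a completed wedge of copies
of $S^{-2}$, together with one $S^{-1}$ in the last case. The map
$|M|\otimes\tau_{\ge2}E\to|M|\otimes E$ then induces a map
\[
|M|\otimes\Sigma^2\pi_2E\to\tau_{[0,1]}(E\otimes|M|),
\]
which is completion at the maximal ideal of $\pi_0E$. The $2$-group $Q_8$ acts
trivially on the line $\pi_2E\otimes_{\pi_0E}\FF_4$. So
Lemma~\ref{lem:Psi}(1) gives a natural isomorphism
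$\Theta\Psi M\cong(M_k\otimes\FF_4)[2]$.

Put $N_1=\Theta\Psi(A^\vee)$, $N_2=\Theta\Psi B$, and $N=\Theta\Psi\br A$.
These are modules concentrated in degree zero on which $-1$ acts trivially.
Hence $(\Theta f_1,\Theta f_2)$ is a split surjection of $V$-modules. Let
$\kappa\in\Ext^2_V(N,\FF_4)$ be the class of $\br A_k\to k$, and put
\[
\gamma=\kappa\circ\Theta f_2\in\Ext^2_V(N_2,\FF_4).
\]
By \eqref{eq:vanish}, $\Phi_V\kappa$ is an isomorphism and $\Phi_VN_1=0$. So
$\Phi_V\gamma$ maps onto $R_V\otimes\FF_4$.

On the other hand, $\Theta f_2$ factors through $(A_k\otimes\FF_4)[1]$ over
$Q_8$, so $\gamma$ inflates to zero on $Q_8$. Write $H^*(V;k)=k[x,y]$. The
central extension $Q_8\to V$ has class $w=x^2+xy+y^2$. By the Hochschild--Serre
spectral sequence, the kernel of inflation on $\Ext^2_V(N_2,\FF_4)$ is
$w\cdot\Hom_V(N_2,\FF_4)$. The image of $\Phi_V\gamma$ therefore lies in the
ideal generated by $w$. But $w$ is not a unit in
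\[
R_V\otimes\FF_4=\FF_4[x,y]\bigl[(xy(x+y))^{-1}\bigr].
\]
This contradiction completes the proof.
\end{proof}

\end{document}
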